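\documentclass[11pt]{amsart}
\usepackage{palatino}
\usepackage{amsmath,amssymb}
\usepackage[breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}

\title{Theta sheaves and the theta map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Brivio and Verra proved that the theta map of $SU_X(r,0)$ is generically injective when $X$ is a general curve of genus $g \gg r$. We give a short proof of their theorem, valid for every rank $r$ and every non-hyperelliptic curve of genus $g \geq 4$. The theta divisor of a general bundle is the determinant of a map of vector bundles, and it has a small resolution to which the Lefschetz theorem applies. It follows that the divisor determines the cokernel of this map, up to transposition and twist. The bundle is then recovered by Fourier--Mukai inversion.
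\end{abstract}

\maketitle

\section{Introduction}

In this paper we recover a general vector bundle on a curve from the Picard group of the smooth part of its theta divisor. Let $X$ be a smooth connected complex projective curve of genus $g$, and let $r \geq 2$. Semistable bundles on $X$ with rank $r$ and trivial determinant have a moduli space $SU_X(r,0)$, whose Picard group is generated by an ample line bundle $\mathcal L$, \cite{DN}. The sections of $\mathcal L$ define the theta map
$$
\theta_r: SU_X(r,0) \dashrightarrow \PP(H^0(\mathcal L)^*).
$$
Our result is the following.

\medskip \noindent
\underline{\bf Main Theorem} {\it If $X$ is not hyperelliptic and $g \geq 4$, then $\theta_r$ is generically injective for every $r \geq 2$.}
\medskip

A general curve of genus $g \geq 4$ is not hyperelliptic. So this contains the theorem of Brivio and Verra \cite{BV}, where $X$ is general and $g \gg r$. The question goes back to Beauville, \cite[6.1]{B}:

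\medskip \noindent
\underline{\bf Speculation} {\it Let $g \geq 3$. The degree of $\theta_r$ onto its image is one for non-hyperelliptic $X$, and two for hyperelliptic $X$.}
\medskip

For $g \geq 4$ the hyperelliptic case also follows from our proof, see Remark \ref{hyp}. The proof does not cover $g = 3$.

Let us review the earlier work. For $X$ not hyperelliptic, $\theta_2$ is an embedding, \cite{BV2}, \cite{vGI}. In arbitrary rank we know of two proofs of generic injectivity.
\begin{itemize}
\item[$\circ$] Brivio and Verra \cite{BV} treat a general curve of genus $g \geq \binom{3r}{r} - 2r - 1$. They reconstruct a Grassmannian from the singularities of a multilinear form. To apply this they show that a determinant map is injective, by induction on $g$ and smoothing of nodal curves.
\item[$\circ$] Hitching and Hoff \cite{HH} treat a Petri general curve of genus $g \geq (2r+2)(2r+1)$. They recover the bundle from the tangent cone to its theta divisor at a suitable point of multiplicity $r+1$, using a theorem of Frobenius on determinants. To produce such a point they use Brill--Noether theory, special extensions and moduli of coherent systems.
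\end{itemize}
In both proofs much of the work goes into building an example with prescribed properties, and this step restricts the curve and its genus. The proof below needs no example and no degeneration. It uses the generality of the bundle only in one application of generic smoothness.

We now outline the method. The theta divisor $\Theta_E$ of a bundle $E$ is defined by the determinant of a map $u: A \to B$ of vector bundles on the Jacobian $J$. We call
$$
\cF_E := \Coker u, \qquad \cG_E := \Coker u^*
$$
the {\it theta sheaves} of $E$. The lines in the kernels of $u$ form a scheme $Q_E \subset \PP(A)$, cut out by sections of ample line bundles. For general $E$ it is a small resolution of $\Theta_E$. By the Lefschetz theorem, the Picard group of the smooth part of $\Theta_E$ is then infinite cyclic modulo $\Pic J$. The two generators are $\cF_E$ and $\cG_E$. In section 3 we deduce:

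\medskip \noindent
\underline{\bf Theorem} {\it Let $g \geq 4$ and let $E$, $E'$ be general bundles with the same theta divisor. Then $\cF_{E'}$ is isomorphic to $\cF_E \otimes M$ or to $\cG_E \otimes M$, for some line bundle $M$ on $J$.}
\medskip

The sheaf $\cF_E$ is the Fourier--Mukai transform of $E$, placed on the Abel--Jacobi curve. The sheaf $\cG_E$ is the transform of a bundle placed on the opposite curve. These two curves are translates of each other only when $X$ is hyperelliptic, and the Main Theorem follows in section 4. The dimension count which shows that $Q_E$ is a small resolution is left to section 5.

Like \cite{BV} and \cite{HH}, we start from the description of $\theta_r$ in \cite{BNR}, but we use no result of those two papers. The other tools are in the textbooks: Picard bundles of line bundles, the Lefschetz theorems and Mukai's equivalence. Several ideas are borrowed. The use of ampleness of dual Picard bundles to study Brill--Noether loci is due to Fulton and Lazarsfeld \cite{FL}; see \cite[\S 2]{L1} for loci attached to a vector bundle. Encoding a determinantal equation by its cokernel is classical, see \cite{B2}, and for subvarieties of $\PP^n$ the divisor class of the cokernel is used to prove uniqueness statements in \cite{FF}. The view of Picard sheaves as Fourier transforms is Mukai's \cite{M}. The alternative between a matrix and its transpose appears in \cite{HH} for the tangent cone.

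\section{Theta sheaves}

From now on $g \geq 4$ and $r \geq 2$. Let $J := \Pic^0(X)$ and let $\vartheta \in H^2(J,\ZZ)$ be the class of its principal polarization. Fix $x_0 \in X$, and let $\cP$ be the Poincar\'e bundle on $X \times J$ which is trivial on $\{x_0\} \times J$. The projections of $X \times J$ to $X$ and $J$ are $p$ and $q$.

Tensoring by a fixed line bundle of degree $g-1$, we identify $SU_X(r,0)$ with the moduli space $\cS$ of semistable bundles of rank $r$ with a fixed determinant of degree $r(g-1)$. It is an irreducible variety. The letters $E$, $E'$ always denote bundles with moduli in $\cS$, so $\chi(E) = 0$.

Fix a reduced effective divisor $D$ of degree $g+2$ on $X$ and put $n := r(g+2)$. A semistable bundle of slope $> 2g-2$ has no $H^1$. Therefore
$$
A := q_*(p^*E(D) \otimes \cP), \qquad B := q_*(p^*(E(D)|_D) \otimes \cP)
$$
are vector bundles of rank $n$ on $J$. Restriction to $D$ gives a map
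$$
u: A \to B.
$$
As a complex in degrees $0$ and $1$, it represents $Rq_*(p^*E \otimes \cP)$, compatibly with base change. In particular, for $L \in J$,
$$
\Ker u_L = H^0(E \otimes L), \qquad \Coker u_L = H^1(E \otimes L).
$$

\begin{lemma} \label{picard}
$A^*$ is ample and $B$ is a direct sum of line bundles in $\Pic^0(J)$. Moreover $\ch A = n - r\vartheta$ and $\ch B = n$.
\end{lemma}

\begin{proof}
$B$ is the sum of $r$ copies of each $\cP|_{\{x\} \times J}$, $x \in D$. This gives both claims on $B$.

For a line bundle $N$ on $X$ of degree $\geq 2g-1$, the Picard bundle $A_N := q_*(p^*N \otimes \cP)$ has ample dual, \cite[VII, \S 2]{ACGH}. If $\deg N$ is large, $E(D)$ embeds in $N^{\oplus m}$ for some $m$. The induced map $A \to A_N^{\oplus m}$ is injective on every fibre. So $A^*$ is a quotient of an ample bundle, hence ample.

Let $\eta$ be the class of $\{x_0\} \times J$. Then $\ch \cP = 1 + \gamma - \eta\vartheta$, with $\gamma \in H^1(X) \otimes H^1(J)$, \cite[VIII, \S 2]{ACGH}. Grothendieck--Riemann--Roch gives $\ch A = q_*\big((r + n\eta)(1 + \gamma - \eta\vartheta)\big) = n - r\vartheta$.
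\end{proof}

Thus $\det u$ is a section of a line bundle of class $r\vartheta$, and so it has zeros. If it is not identically zero, its divisor $\Theta_E$ is the {\it theta divisor} of $E$. The theta divisors all lie in one linear system on $J$. By \cite{BNR}, see also \cite[1.4]{B}, this system can be identified with $\PP(H^0(\mathcal L)^*)$ in such a way that
\begin{equation} \label{bnr}
\theta_r([E]) = \Theta_E .
\end{equation}

\begin{definition}
Assume that $E$ has a theta divisor. The {\it theta sheaves} $\cF_E$ and $\cG_E$ are defined by the exact sequences
\begin{equation} \label{res}
0 \to A \xrightarrow{\ u\ } B \to \cF_E \to 0, \qquad 0 \to B^* \xrightarrow{\ u^*\ } A^* \to \cG_E \to 0 .
\end{equation}
\end{definition}

Both are annihilated by $\det u$, so they are sheaves on $\Theta_E$. As sheaves on $J$, by Lemma \ref{picard}, they satisfy
\begin{equation} \label{ch}
\ch \cF_E = \ch \cG_E = r\vartheta .
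\end{equation}

\section{Theta sheaves and theta divisors}

Let $\pi: \PP(A) \to J$ be the bundle of lines in the fibres of $A$; its dimension is $g+n-1$. The composition $\cO(-1) \to \pi^*A \to \pi^*B$ is a section of the rank $n$ bundle $\pi^*B \otimes \cO(1)$. We denote its zero scheme by
$$
Q_E \subset \PP(A).
$$
The points of $Q_E$ are the pairs $(L, \langle s \rangle)$ with $L \in J$ and $0 \neq s \in H^0(E \otimes L)$. We also consider the closed sets
$$
\Sigma_E := \{ L \in J \mid h^0(E \otimes L) \geq 2 \}, \qquad Z_E := Q_E \cap \pi^{-1}(\Sigma_E).
$$

\begin{definition} \label{good}
$E$ is a {\it good bundle} if
\begin{enumerate}
\item $Q_E$ is smooth of pure dimension $g-1$,
\item $\dim Z_E \leq g-3$.
\end{enumerate}
\end{definition}

A good bundle has a theta divisor, because $\pi(Q_E) \neq J$. The goal of this section is to recover the theta sheaves from that divisor.

\begin{theorem} \label{recover}
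Let $E$ and $E'$ be good bundles with $\Theta_E = \Theta_{E'}$. Then there is a line bundle $M$ on $J$ such that
$$
\cF_{E'} \cong \cF_E \otimes M \quad \text{or} \quad \cF_{E'} \cong \cG_E \otimes M .
$$
\end{theorem}

We use the Lefschetz hyperplane theorem in the form given by Sommese, \cite{S}, \cite[Theorem 7.1.1]{L2}:

\medskip \noindent
{\it Let $Y$ be a smooth connected projective variety and let $Q \subset Y$ be the zero locus of a section of an ample vector bundle of rank $n$. Then $H^i(Y,\ZZ) \to H^i(Q,\ZZ)$ is an isomorphism for $i < \dim Y - n$.}
\medskip

Suppose in addition that $Q$ is smooth and $\dim Y - n \geq 3$. Then $Q$ is connected, and $H^i(\cO_Y) \cong H^i(\cO_Q)$ for $i \leq 2$ by the Hodge decomposition. By the exponential sequence, the restriction $\Pic Y \to \Pic Q$ is then an isomorphism.

\begin{lemma} \label{pic}
Let $E$ be a good bundle and let $U := \Theta_E - \Sigma_E$. Then:
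\begin{enumerate}
\item $U$ is the smooth locus of $\Theta_E$,
\item the cokernel of the restriction $\Pic J \to \Pic U$ is infinite cyclic,
\item $\cF_E|_U$ and $\cG_E|_U$ are line bundles, and their classes are the two generators of this cokernel.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Near a point of $U$ we can choose frames in which $u$ is the diagonal matrix $\mathrm{diag}(f, 1, \dots, 1)$, where $f$ is an equation of $\Theta_E$. This shows that $\pi: Q_E - Z_E \to U$ is an isomorphism of schemes, so $U$ is smooth. At a point of $\Sigma_E$ the corank of $u$ is at least two. So $\det u$ vanishes there to order at least two, and $\Theta_E$ is singular.

(2) By Lemma \ref{picard}, $\pi^*B \otimes \cO(1)$ is a direct sum of ample line bundles. Also $\dim \PP(A) - n = g-1 \geq 3$. Hence $Q_E$ is irreducible and $\Pic Q_E \cong \Pic \PP(A)$. Since $Q_E$ is smooth and $Z_E$ has codimension at least two in it, we obtain
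$$
\Pic U \cong \Pic Q_E \cong \Pic \PP(A) = \Pic J \oplus \ZZ \cdot \cO(1).
$$

(3) The local form of $u$ gives an exact sequence of vector bundles on $U$,
$$
0 \to \cO(-1) \to A|_U \to B|_U \to \cF_E|_U \to 0 .
$$
Dualizing it, we find $\cG_E|_U \cong \cO(1)$. Taking determinants, we find $\cF_E|_U \cong \cO(-1) \otimes (\det B \otimes \det A^*)|_U$.
\end{proof}

\begin{proof}[\underline{Proof of Theorem \ref{recover}}]
By Lemma \ref{pic} (1), the two bundles define the same set $\Sigma := \Sigma_E = \Sigma_{E'}$ and the same variety $U$. By the lemma for $E'$, the class of $\cF_{E'}|_U$ generates the cokernel of $\Pic J \to \Pic U$. By the lemma for $E$, it is therefore the class of $\cF_E|_U$ or of $\cG_E|_U$. So one of the required isomorphisms exists over $J - \Sigma$, for some $M \in \Pic J$.

It remains to extend it across $\Sigma$. The set $\Sigma = \pi(Z_E)$ has codimension at least three in $J$. So the local cohomology sheaves $\mathcal H^k_\Sigma$ of a vector bundle on $J$ vanish for $k \leq 2$. By \eqref{res}, $\mathcal H^0_\Sigma$ and $\mathcal H^1_\Sigma$ then vanish for $\cF_{E'}$, $\cF_E \otimes M$ and $\cG_E \otimes M$. This means that each of these sheaves is the direct image of its restriction to $J - \Sigma$. Hence the isomorphism extends to $J$.
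\end{proof}

\section{Theta sheaves and the theta map of $SU_X(r,0)$}

We now pass from the theta sheaves back to the bundle, and prove the main result.

\begin{theorem} \label{main}
If $X$ is not hyperelliptic, then $\theta_r$ is injective on a dense open subset of $\cS$.
\end{theorem}

Let $\hat J := \Pic^0(J)$ and let $\hat{\cP}$ be the normalized Poincar\'e bundle on $\hat J \times J$. Mukai's theorem \cite[Theorem 2.2]{M} states that the functor
$$
\Phi: D^b(\hat J) \to D^b(J), \qquad \Phi(-) := R\,\mathrm{pr}_{2*}(\mathrm{pr}_1^*(-) \otimes \hat{\cP}),
$$
is an equivalence of the bounded derived categories of coherent sheaves.

Define $j: X \to \hat J$ by $j(x) := \cP|_{\{x\} \times J}$. By the autoduality of the Jacobian we may identify $\hat J$ with $\Pic^0(X)$ so that $j$ is the Abel--Jacobi embedding $x \mapsto [x - x_0]$. We write $\hat J$ additively. Each $M \in \hat J$ gives two embeddings $M \pm j: X \to \hat J$, and
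$$
((M \pm j) \times \mathrm{id}_J)^* \hat{\cP} \cong \cP^{\pm 1} \otimes q^*M .
$$
This is the seesaw principle: the two sides agree on every $\{x\} \times J$ and are trivial on $X \times \{0\}$. By the projection formula, for any bundle $W$ on $X$,
$$
\Phi((M \pm j)_* W) \cong Rq_*(p^*W \otimes \cP^{\pm 1}) \otimes M .
$$
We know that $u$ represents $Rq_*(p^*E \otimes \cP)$. By relative Serre duality $u^*$, placed in degrees $0$ and $1$, represents $Rq_*(p^*(K_X \otimes E^*) \otimes \cP^{-1})$. So, if $E$ has a theta divisor,
\begin{equation} \label{fm}
\begin{aligned}
\cF_E \otimes M &\cong \Phi\big((M + j)_* E\big)[1], \\
\cG_E \otimes M &\cong \Phi\big((M - j)_* (K_X \otimes E^*)\big)[1].
\end{aligned}
\end{equation}

\begin{proposition} \label{inversion}
Let $E$ and $E'$ have theta divisors, and let $M$ be any line bundle on $J$.
\begin{enumerate}
\item If $\cF_{E'} \cong \cF_E \otimes M$, then $E' \cong E$.
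\item If $\cF_{E'} \cong \cG_E \otimes M$, then $X$ is hyperelliptic and $E' \cong \iota^*(K_X \otimes E^*)$, where $\iota$ is the hyperelliptic involution.
\end{enumerate}
\end{proposition}

\begin{proof}
In both cases \eqref{ch} gives $r\vartheta = r\vartheta \cdot \ch M$, hence $\vartheta \cdot c_1(M) = 0$. Since $g \geq 3$, multiplication by $\vartheta$ is injective on $H^2(J,\mathbb Q)$, by the hard Lefschetz theorem. So $c_1(M) = 0$, that is, $M \in \hat J$. We can therefore apply \eqref{fm} and Mukai's theorem.

(1) We obtain $j_*E' \cong (M + j)_*E$. Comparing supports, we see that translation by $M$ preserves $j(X)$. So it preserves the sum of $g-1$ copies of $j(X)$, which is a divisor defining the principal polarization. Hence $M = 0$ and $E' \cong E$.

(2) We obtain $j_*E' \cong (M - j)_*(K_X \otimes E^*)$, so $j(X) = M - j(X)$. Thus for each $x \in X$ there is $y \in X$ such that $x + y$ lies in the fixed divisor class $M + [2x_0]$. This class is then a $g^1_2$. So $X$ is hyperelliptic and $M - j = j \circ \iota$, which gives the formula for $E'$.
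\end{proof}

\begin{proof}[\underline{Proof of Theorem \ref{main}}]
By Theorem \ref{general} below, there is a dense open subset of $\cS$ whose points are good stable bundles. Let $E$ and $E'$ be two of them with the same image under $\theta_r$. Then $\Theta_E = \Theta_{E'}$ by \eqref{bnr}. By Theorem \ref{recover} we are in one of the two cases of Proposition \ref{inversion}. The second is impossible, since $X$ is not hyperelliptic. Hence $E' \cong E$.
\end{proof}

\begin{remark} \label{hyp}
Let $X$ be hyperelliptic of genus $g \geq 4$. The same proof shows that the fibres of $\theta_r$ on this open set have at most two points. Beauville observes in \cite[\S 6]{B} that $\theta_r$ factors through the non-trivial involution $W \mapsto \iota^*W^*$ of $SU_X(r,0)$. So $\theta_r$ has degree exactly two onto its image.
\end{remark}

\section{The dimension count for a general bundle}

It remains to prove the following statement.

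\begin{theorem} \label{general}
A general stable bundle $E$ in $\cS$ is good.
\end{theorem}

Let $k \in \{1,2\}$ and $e \in \{0,2\}$. The slope of $E(D - ex_0)$ is still $> 2g-2$. So the construction of section 2 applies to $E(-ex_0)$, and gives a map $u: A \to B$ of bundles of ranks $n - re$ and $n$. Consider the Grassmann bundle of $k$-dimensional subspaces in the fibres of $A$, with tautological subbundle $\mathcal V$. On it $u$ induces a section $\sigma$ of $\mathcal V^* \otimes B$. The zero scheme of $\sigma$ parametrizes the pairs $(L,V)$ such that
$$
L \in J, \qquad V \subset H^0(E(-ex_0) \otimes L), \qquad \dim V = k .
$$
Let $G_{k,e}(E)$ be its open subscheme where the evaluation $V \otimes \cO_X \to E(-ex_0) \otimes L$ is injective as a map of sheaves. For $k = 1$ this condition is automatic; in particular $G_{1,0}(E) = Q_E$.

The next lemma is the usual first order computation of Brill--Noether theory. For $Q_E$ it also follows from Laumon's results on very stable bundles, \cite{La}.

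\begin{lemma} \label{count}
For general $E$, the scheme $G_{k,e}(E)$ is empty or smooth of pure dimension $g - k(k + re)$.
\end{lemma}

\begin{proof}
The stable locus of $\cS$ is smooth and dense, and \'etale locally it carries a universal bundle. So we can choose an irreducible variety $T$, \'etale over this locus, with a universal family $\{E_t\}_{t \in T}$. The tangent space to $T$ at $t$ is $H^1(\End_0 E_t)$, where $\End_0$ is the sheaf of traceless endomorphisms. Consider the family of bundles $F = E_t(-ex_0) \otimes L$ over $T \times J$. Its Kodaira--Spencer map identifies the tangent space at $(t,L)$ with
$$
H^1(\End_0 F) \oplus H^1(\cO_X) = H^1(\End F).
$$

Perform the construction above over $T \times J$. Then $\sigma$ is a section of a bundle of rank $kn$ on a smooth variety of dimension $\dim T + g + k(n - re - k)$. The schemes $G_{k,e}(E_t)$ are the fibres over $T$ of an open subscheme $G$ of its zero scheme.

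We claim that $d\sigma$ is surjective at each point $(t,L,V)$ of $G$. Its target is $\Hom(V, B_{(t,L)})$. The tangent space $\Hom(V, A_{(t,L)}/V)$ to the Grassmannian is mapped onto the subspace $\Hom(V, \mathrm{Im}\, u_{(t,L)})$. So it suffices to prove the surjectivity of the induced map
$$
c: H^1(\End F) \to \Hom(V, \Coker u_{(t,L)}) = \Hom(V, H^1(F)).
$$
Let $\xi \in H^1(\End F)$ correspond to the first order deformation $0 \to F \to \tilde F \to F \to 0$. Since $u$ computes cohomology after any base change, $c(\xi)$ is the restriction to $V$ of the coboundary $H^0(F) \to H^1(F)$ of this sequence. Up to sign, this is cup product with $\xi$. In other words, $c$ is induced on $H^1$ by the map of sheaves
$$
F^* \otimes F \to V^* \otimes F
$$
obtained by transposing the evaluation. This map is generically surjective, because $V \otimes \cO_X \to F$ is injective. On a curve, a generically surjective map of coherent sheaves is surjective on $H^1$. This proves the claim.

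So $G$ is empty or smooth of pure dimension $\dim T + g - k(k+re)$. The lemma follows by generic smoothness, applied to $G \to T$.
\end{proof}

\begin{proof}[\underline{Proof of Theorem \ref{general}}]
Condition (1) of Definition \ref{good} is Lemma \ref{count} for $k = 1$, $e = 0$; note that $Q_E$ is not empty, since $\det u$ has zeros.

To check condition (2), let $(L, \langle s \rangle) \in Z_E$. Choose a two-dimensional space $V \subset H^0(E \otimes L)$ containing $s$. There are two possibilities.

\smallskip \noindent
(a) {\it The evaluation $V \otimes \cO_X \to E \otimes L$ is injective.} Then $(L,V) \in G_{2,0}(E)$. The points of this type lie in the image of a $\PP^1$-bundle over $G_{2,0}(E)$. By Lemma \ref{count} this image has dimension at most $(g-4) + 1 = g-3$.

\smallskip \noindent
(b) {\it The evaluation has rank one.} Then $V \subset H^0(N)$ for a line subbundle $N$ of $E \otimes L$. Since $X$ is not rational, $\deg N \geq 2$. So $s$ vanishes on some divisor $x + y$, and it comes from a section of $E(-2x_0) \otimes L'$, where $L' := L(2x_0 - x - y) \in J$. The points of this type therefore lie in the image of the natural morphism $G_{1,2}(E) \times X^2 \to Q_E$. By Lemma \ref{count} this image has dimension at most $(g - 1 - 2r) + 2$, which is $\leq g-3$ because $r \geq 2$.

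\smallskip
Hence $\dim Z_E \leq g-3$. This proves the theorem, and completes the proof of the Main Theorem.
\end{proof}

\end{document}
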